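\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=24mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cE{\mathcal E}
\def\cD{\mathcal D}
\def\cQ{\mathcal Q}
\def\cN{\mathcal N}

\begin{document}

\title{Diffusion in a high-contrast random environment at the percolation threshold and its limit Markov semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the scaling limit of a symmetric random walk in a planar medium whose two phases are the two colours of critical percolation, when the contrast grows with the length scale. The semigroups converge to a conservative Markov semigroup on $L^2(\R^2)$, and its Dirichlet form is given explicitly in terms of the conformal loop ensemble $\mathrm{CLE}_6$. The limits form a one-parameter family whose endpoint is the scaling limit of de Gennes' termite.
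\end{abstract}

\section{Introduction}

This paper is about the large time behaviour of a symmetric random walk in a planar medium made of two phases, with conductivities $1$ and $\delta\ll1$. The phases are the two colours of critical percolation. Neither of them is connected, and both have components of all sizes. We let $\delta$ tend to zero together with the size of the microstructure and determine the limit of the Markov semigroups.

The classical limit of this kind is the double porosity model \cite{ADH,Al}, extended to random media in \cite{BMP}. Amaziane, Piatnitski and Zhizhina \cite{APZ} constructed the limit Markov semigroup and proved convergence to it for separated inclusions of finitely many shapes. Their example is Bernoulli percolation with all clusters above a fixed size removed. The geometric assumptions were relaxed in \cite{CCV}, and in \cite{BDG} the inclusions need not be uniformly bounded or separated. In all these works the well conducting phase is connected and homogenizes on its own.

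This is no longer so at the percolation threshold. For fixed $\delta$ the effective conductivity of a self-dual planar medium is $\sqrt\delta$, see \cite{Dy}. The scaling theory of Efros and Shklovskii \cite{ES} and Straley \cite{St} predicts that this value is reached only beyond the length at which the resistance of a critical cluster is of order $\delta^{-1/2}$. At that length both phases matter. At shorter lengths the good conductor acts as a superconductor, and the walk in such a mixture is the ``termite'' of de Gennes \cite{dG}.

Rigorous results are known on either side of this problem. The works \cite{AK,AKL} bound from above the length beyond which a general high-contrast medium homogenizes; a critical two-phase medium is a motivating example in \cite{AK}. For $\delta=0$ the walk stays in one cluster. \DJ ankovi\'c, Markering, Miller and Yuan \cite{DMMY} recently proved that this walk and the resistance metric of the cluster converge to the objects constructed on $\mathrm{CLE}_6$ gaskets in \cite{AMY,MY}. We know of no earlier scaling limit that involves both phases.

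Our result is the following. Let $r_n=n^{\beta+o(1)}$ be the order of the resistance of a critical cluster of diameter $n$, and suppose that $\delta r_n^2\to\theta\in[0,\infty)$. Rescale space by $n$ and time by $n^2/(\delta r_n)$. Then the semigroups converge to a random Markov semigroup on $L^2(\R^2)$, which is determined by $\theta$ and the loop ensemble (Theorem \ref{main}). Its form is $\theta^{-1}\cE_\Gamma+\cD_\Gamma$. Here $\cE_\Gamma$ is the energy of the current along the conducting gaskets, and $\cD_\Gamma$, defined in \eqref{DGamma}, is the energy of the current that leaks across the other gaskets. For $\theta=0$ the limit is self-similar with time exponent $2-\beta$. For $\theta>0$ the relaxation time of a box of size $s$ is of order $s^{2-\beta}$ for small $s$ and of order $s^2$ for large $s$.

The limit is not obtained by joining together the diffusions of \cite{DMMY}. The macroscopic clusters occupy a vanishing fraction of the area, so our walk spends almost all its time away from them. Moreover, the leakage current goes \emph{across} the poorly conducting clusters, using conducting clusters of all sizes on its way, whereas \cite{DMMY} describes currents \emph{along} a cluster.

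Our approach is to apply planar duality in one phase only. This turns the leakage current into a circle-valued potential on the poorly conducting clusters. The two phases then interact through integrals along their common boundaries, and the main point is that the small scales contribute little to these integrals. We prove this by the dyadic method of Young \cite{Yo}. Partial Legendre transforms are familiar in the theory of composites \cite{CG}, and our compactness argument is a version of the Courant--Lebesgue lemma.

The convergence theorem of \cite{DMMY} is an essential input. Since we need it for both colours, we work with the self-dual discretization of the medium. We prove convergence of semigroups and of finite-dimensional distributions. We do not treat convergence in path space or the regime $\delta r_n^2\to\infty$.

\section{Problem setup}

Let $\mathbb T$ be the triangular lattice. We identify its sites with $\Z^2$, using axes at the angle $\pi/3$. Distances and diameters refer to the maximum norm $|\cdot|$ in these coordinates, and $B(z,a)=\{x:|x-z|\le a\}$. The letters $j,k$ always denote powers of two, $1,2,4,\dots$, and $c,C$ denote positive deterministic constants.

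Each site is black or white with probability $1/2$, independently of the others. An edge, a path or a triangle is called black (white) if all its sites are. A cluster is a maximal connected set of sites of one colour. Almost surely (a.s.) all clusters are finite.

\paragraph{The network.}
The \emph{nodes} of the network $\cN$ are the black sites and the white triangles; the latter are placed at their centres. If a triangle $t$ has exactly one black vertex, let $v(t)$ be this vertex. If $t$ is white, let $v(t)=t$. There are two kinds of edges:
\begin{itemize}
\item each black edge of $\mathbb T$ is a \emph{strong} edge, of conductance $1$;
\item each white edge of $\mathbb T$, with adjacent triangles $t$ and $t'$, is crossed by a \emph{weak} edge $v(t)v(t')$, of conductance $\delta$.
\end{itemize}
Thus the operator $\mathrm{div}(a\nabla)$ of the two-coloured hexagonal mosaic is discretized on the lattice in the black phase and on the dual lattice in the white phase.

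The graph $\cN$ is connected and planar. It has one face around each white site, and its other faces are the black triangles. Hence \emph{the planar dual of $\cN$ is the network of the reversed colouring}, and duality exchanges strong and weak edges.

For a function $u$ on the nodes and a function $f$ on the white sites we put
\[
\cE(u)=\sum_{\text{strong edges}}|\nabla u|^2,\qquad
\cD(u)=\sum_{\text{weak edges}}|\nabla u|^2,\qquad
\cE^*(f)=\sum_{\text{white edges}}|\nabla f|^2 .
\]
We call $u$ \emph{flat} if $\cE(u)=0$. By $R_U(a,b)$ we denote the effective resistance between two sites of the same colour in the subgraph of $\mathbb T\cap U$ of that colour, with unit conductances, and $R=R_{\R^2}$.

Each node is given a cell. A white triangle is its own cell, and any other triangle is shared equally among its black vertices. A function on the nodes is regarded as a function on $\R^2$ that is constant on the cells. The walk $\mathcal X^\delta$ jumps along an edge at a rate equal to the conductance of the edge divided by the area of the current cell. Its Dirichlet form is $\cE+\delta\cD$.

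\paragraph{Interfaces.}
The boundaries between black and white hexagons form disjoint loops, which we orient so that black is on the left. A loop is recorded as the cyclic sequence $(x_i,y_i)$ of the edges it crosses, with $x_i$ black and $y_i$ white. At each step exactly one of $x_i,y_i$ moves to a neighbour. An \emph{arc} $J$ is a sequence of consecutive steps, and $x_J$ is its first black site. Its diameter is that of the set of all its sites. Arcs are called disjoint if they share no step. A cluster \emph{surrounds} a point if its outer boundary loop does.

A \emph{$1$-form} is a finitely supported real antisymmetric function $\alpha$ on the oriented white edges, with the convention $\alpha(y,y)=0$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and norm in $\ell^2$. We say that $\alpha$ is \emph{$m$-exact} if its circulation vanishes along all white circuits of diameter at most $m$. For a function $g$ on the black sites put
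\[
\int_J g\alpha=\sum_{i\in J}g(x_i)\,\alpha(y_i,y_{i+1}),\qquad \alpha(J)=\int_J\alpha,\qquad
I(g,\alpha)=\sum_{\text{loops }\ell}\int_\ell g\alpha .
\]
If $t$ is the triangle to the left of a white edge $e$ and $t'$ the one to the right, let $\nabla^\perp u(e)=u(v(t))-u(v(t'))$. Then $\cD(u)=\|\nabla^\perp u\|^2$. Grouping the terms by triangles gives
\begin{equation}\label{stokes}
\langle\nabla^\perp u,\alpha\rangle=I(u,\alpha)+\sum_{t\text{ white}}u(t)\oint_{\partial t}\alpha .
\end{equation}
If $\gamma$ is a simple white circuit, oriented counterclockwise, then the indicator $\chi$ of the nodes inside $\gamma$ is flat, and
\begin{equation}\label{circ}
\oint_\gamma\alpha=\langle\nabla^\perp\chi,\alpha\rangle .
\end{equation}

\paragraph{The limit of the environment.}
By \cite{CN} the loops, scaled by $1/n$, converge to the nested loop ensemble $\Gamma=\mathrm{CLE}_6$ of the whole plane. The limits of the clusters are the black and white \emph{gaskets} of $\Gamma$. As in \cite{DMMY}, a gasket $K$ is an abstract compact space with a continuous map $\pi:K\to\R^2$; two points of $K$ on opposite sides of a pinch point have the same image. By \cite{MY}, $K$ carries a canonical resistance metric $d_K$, which is determined by the gasket. We use the following result.

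\begin{theoremA}[\cite{CN}; {\cite[Theorem 1.1 and Corollary 1.2]{DMMY}}; \cite{MY}]
There is a positive sequence $r_n$, regularly varying with an index $\beta\in[3/4,4/3]$, and a coupling of critical colourings $\omega_n$ with $\Gamma$, such that a.s.\ the following holds.
\begin{itemize}
\item[(a)] Each loop $\ell$ and each gasket $K$ has a counterpart $\ell_n$, $K_n$ in $\omega_n$ for large $n$. For any $s,L>0$ and large $n$, all loops and clusters of diameter at least $sn$ that meet $B(0,Ln)$ are counterparts of members of a fixed finite family.
\item[(b)] The spaces $(K_n,r_n^{-1}R)$ and $(K,d_K)$ embed isometrically in a common metric space in which $K_n\to K$ in the Hausdorff distance, and $x_n\to x$ implies $n^{-1}x_n\to\pi(x)$.
\item[(c)] In suitable parametrizations $n^{-1}\ell_n\to\ell$ uniformly. The black and white sides of $\ell_n$ converge uniformly to the continuous lifts $\ell^{b}$, $\ell^{w}$ of $\ell$ to the two gaskets that it bounds.
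\end{itemize}
\end{theoremA}

\begin{remark}
In \cite{DMMY} the convergence is stated for one cluster at a time in a rhombus, both for the resistance metric and for the path metric, which defines the topology of $K$. We explain the passage to the form above.

With high probability the clusters that meet a given box lie inside a much larger rhombus. Looking at one cluster in two rhombi of proportional sizes shows that $r_{[\lambda n]}/r_n$ converges. So $r_n$ varies regularly, and its index is the exponent in $r_n=n^{\beta+o(1)}$. Lemma \ref{moments} below uses only the one-cluster statement, and it shows that the path and resistance metrics are uniformly equivalent. A joint subsequential limit is therefore a metric on the gasket of the limiting loop ensemble. Under its law this metric is a function of the gasket, so the convergence is joint for all clusters and loops. The same lemma makes the sides of the loops equicontinuous. Finally, a continuous lift of $\ell$ is unique, because $\pi$ is injective except over four-arm points. These form a set of dimension at most $3/4$ by \cite{SW}, so this set contains no arc of $\ell$.
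\end{remark}

By Potter's bounds for regularly varying sequences,
\begin{equation}\label{potter}
c\,(n/m)^{1/2}\le r_n/r_m\le C\,(n/m)^{3/2},\qquad 1\le m\le n .
\end{equation}

\paragraph{The scaling.}
Let $\delta_n>0$ and $\theta_n=\delta_nr_n^2$. In the environment $\omega_n$ we consider the process
\begin{equation}\label{Xn}
\mathcal X_n(t)=n^{-1}\mathcal X^{\delta_n}\Big(\frac{n^2\,t}{\delta_nr_n}\Big).
\end{equation}
With $\iota_nu(x)=u(nx)$, its Dirichlet form in $L^2(\R^2)$ is
\begin{equation}\label{Qn}
\cQ_n(\iota_nu)=\theta_n^{-1}\,r_n\cE(u)+r_n^{-1}\cD(u).
\end{equation}
We put $\cQ_n=+\infty$ outside the range of $\iota_n$. The semigroup of $\mathcal X_n$, composed with the orthogonal projection onto this range, is denoted by $T_n(t)$. We also write
\[
E_n(u)=r_n\cE(u)+r_n^{-1}\cD(u).
\]

\section{The limit operator}

For a finite subset $S$ of a gasket $K$, let $\cE_S$ be the energy form of the unique network on $S$ whose effective resistances are given by $d_K$. The resistance form of $K$ is $\cE_K(u)=\sup_S\cE_S(u|_S)$, see \cite{Ki}. For a function $u$ on the disjoint union of the black gaskets and a function $f$ on that of the white gaskets, put
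\[
\cE_\Gamma(u)=\sum_{K\text{ black}}\cE_K(u),\qquad \cE^*_\Gamma(f)=\sum_{K\text{ white}}\cE_K(f).
\]
Let $\mathfrak U$ be the set of real $u$ with $\cE_\Gamma(u)<\infty$ that vanish outside a bounded part of the plane. Let $\mathfrak T$ be the set of $f$ with values in the unit circle such that $\cE_\Gamma^*(f)<\infty$ and, for some $L$, $f=1$ on every gasket not contained in $B(0,L)$.

Given $u\in\mathfrak U$ and $f\in\mathfrak T$, cut each loop $\ell$ of diameter at least $s$ into finitely many arcs $J=[t_J,t_J']$ of diameter less than $s$. We define
\begin{equation}\label{IGamma}
I_\Gamma(u,f)=\sum_\ell\oint_\ell u\;d\arg f:=\lim_{s\to0}\ \sum_\ell\sum_J u(\ell^b(t_J))\,\Big[\arg f(\ell^w(t))\Big]_{t_J}^{t_J'} ,
\end{equation}
where the argument is continued along the arc. The leakage energy is
\begin{equation}\label{DGamma}
\cD_\Gamma(u)=\sup\Big\{\frac{I_\Gamma(u,f)^2}{\cE^*_\Gamma(f)}\ :\ f\in\mathfrak T,\ \cE_\Gamma^*(f)>0\Big\}.
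\end{equation}
Here $\arg f$ plays the role of a stream function of the leakage current. Its windings around the black gaskets are the net currents that leave them. Let $\mathfrak F=\{u\in\mathfrak U:\cD_\Gamma(u)<\infty\}$.

The gaskets have zero area, so $u$ still has to be extended to the plane. Almost every point $x$ is surrounded by arbitrarily small black gaskets. Let $u_s(x)$ be the maximum of $u$ on the outermost black gasket of diameter less than $s$ that surrounds $x$, and put
\begin{equation}\label{ubar}
\bar u=\lim_{s\to0}u_s\quad\text{in }L^2(\R^2).
\end{equation}
For $\theta\in[0,\infty)$ we define $\cQ^\theta$ as the lower semicontinuous envelope in $L^2(\R^2)$ of the functional
\begin{equation}\label{Qtheta}
v\longmapsto\inf\big\{\theta^{-1}\cE_\Gamma(u)+\cD_\Gamma(u)\ :\ u\in\mathfrak F,\ \bar u=v\big\}.
\end{equation}
For $\theta=0$ the first term is $0$ if $u$ is constant on each black gasket, and $+\infty$ otherwise. Clearly $\cQ^\theta$ is nonincreasing in $\theta$.

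\begin{proposition}\label{welldef}
Almost surely, the limit \eqref{IGamma} exists for all $u\in\mathfrak U$, $f\in\mathfrak T$ and does not depend on the choice of arcs, the limit \eqref{ubar} exists for all $u\in\mathfrak F$, and each $\cQ^\theta$ is a densely defined Dirichlet form in $L^2(\R^2)$.
\end{proposition}

This will be proved in the next section. The \emph{limit operator} $A^\theta$ is the generator of $\cQ^\theta$, and $T^\theta(t)=e^{tA^\theta}$.

We say that $u_n\to u$ \emph{on the gaskets} if $u_n(x_n)\to u(x)$ whenever $K_n\ni x_n\to x\in K$, for every black gasket $K$. The same term is used for white gaskets. We need a standard property of resistance forms.

\begin{lemma}\label{resforms}
(i) Let $r_n\cE(u_n)$ be bounded, and let $\max_{K_n}|u_n|$ be bounded for each black gasket $K$. Then a subsequence converges on the gaskets to some $u$ with $\cE_\Gamma(u)\le\liminf r_n\cE(u_n)$.

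(ii) For $u\in\mathfrak U$ there are $u_n\to u$ on the gaskets with $r_n\cE(u_n)\to\cE_\Gamma(u)$. One can take $u_n=0$ except on counterparts of gaskets where $u\not\equiv0$, and $\cE(u_n)=0$ if $\cE_\Gamma(u)=0$.

Both statements also hold for circle-valued functions on the white gaskets, with $\mathfrak T$ in place of $\mathfrak U$ and the value $1$ in place of $0$.
\end{lemma}

\begin{proof}
The inequality $|u_n(a)-u_n(b)|^2\le R(a,b)\,\cE(u_n)$ gives equicontinuity. Let $S_n\subset K_n$ converge point by point to a finite set $S\subset K$. The trace of $r_n\cE$ on $S_n$ converges to $\cE_S$, since its inverse on charges of total mass zero is a linear function of the resistances. This proves (i).

For (ii), extend $u|_S$ harmonically from $S_n$ to $K_n$, and let $S$ increase slowly to a dense subset of $K$. Do this on a slowly growing finite family of gaskets, and put $u_n=0$ elsewhere. In the circle-valued case divide the resulting complex function by its modulus. The modulus tends to $1$ uniformly, so the energy increases at most by a factor $1+o(1)$.
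\end{proof}

\section{The semigroup convergence}

\begin{theorem}[Main theorem]\label{main}
Suppose that $\delta_nr_n^2\to\theta\in[0,\infty)$. Then, in the coupling of Theorem A, for every $F\in L^2(\R^2)$ and every $t>0$,
\[
\|T_n(t)F-T^\theta(t)F\|_{L^2(\R^2)}\to0\quad\text{in probability as }n\to\infty .
\]
\end{theorem}

We use the following criterion, in which the forms need not be densely defined.

\begin{theoremB}[see \cite{Mo}]
Let $\cQ_n$ be closed nonnegative quadratic forms on a Hilbert space, and let a functional $\cQ$ satisfy two conditions:
\begin{itemize}
\item[a)] if $v_n\to v$ weakly, then $\liminf\cQ_n(v_n)\ge\cQ(v)$;
\item[b)] every $v$ is the strong limit of a sequence $v_n$ with $\limsup\cQ_n(v_n)\le\cQ(v)$.
\end{itemize}
Then $\cQ$ is a closed quadratic form, and the associated semigroups converge strongly for each $t>0$.
\end{theoremB}

Our estimates involve random variables $V_k(z)\ge1$, $z\in k\Z^2$, defined in Appendix 2. They depend only on the colouring, and $\sup_{k,z}\mathbb E\,V_k(z)^q<\infty$ for every $q$. In the environment $\omega_n$ put
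\begin{equation}\label{Zn}
Z_n=1+\sup_{k\le n}\ \sup_{z\in k\Z^2}\ V_k(z)\Big(\frac{k}{n+|z|}\Big)^{1/100}.
\end{equation}
Summing the moments of order $300$ over $k$ and $z$, we get $\sup_n\mathbb EZ_n<\infty$. For a fixed realization, call a subsequence of indices $n$ \emph{regular} if $Z_n$ is bounded along it. By Fatou's lemma regular subsequences exist a.s.

\begin{theorem}\label{mosco}
Almost surely, if $\theta_n\to\theta\in[0,\infty)$, then $\cQ_n$ and $\cQ^\theta$ satisfy a) and b) along every regular subsequence.
\end{theorem}

Theorem \ref{main} follows from this. Indeed, for every $a$ the product $\mathbf 1_{\{Z_n\le a\}}\|T_n(t)F-T^\theta(t)F\|$ tends to zero a.s., and $\mathbb P(Z_n>a)\le C/a$.

The proof of Theorem \ref{mosco} rests on two propositions, proved in Appendix 2. The first shows that the interaction of the phases is carried by finitely many arcs, up to a small error.

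\begin{proposition}\label{young}
Let $0<\eps\le1\le L$, $n\ge200/\eps$ and $1/n\le s\le\eps/40$.

(i) The ends of a monochromatic path of diameter at most $sn$ that meets $B(0,Ln)$ satisfy $R(a,b)\le CZ_nLs^{1/4}r_n$.

(ii) Let $\alpha$ be an $\eps n$-exact $1$-form supported in $B(0,Ln)$. For every function $g$ and every family of disjoint arcs of diameter at most $sn$,
\begin{equation}\label{Y1}
\sum_J\Big|\int_Jg\alpha-g(x_J)\,\alpha(J)\Big|\le CZ_n^2L\,s^{1/4}\,r_n\,\cE(g)^{1/2}\|\alpha\| .
\end{equation}
If $|g|\le b$ on all loops of diameter at least $\eps n/200$, then
\begin{equation}\label{Y2}
|I(g,\alpha)|\le C(\eps,L)\,Z_n^2\,\big(b+r_n^{1/2}\cE(g)^{1/2}\big)\,r_n^{1/2}\|\alpha\| .
\end{equation}
\end{proposition}

The second proposition takes the place of the extension operators used in the double porosity theory. Let $\cE_{k,z}$ and $\cD_{k,z}$ be the energies restricted to $B(z,16k)$, and let $z_k(x)$ be a point of $k\Z^2$ nearest to $x$. For a function $u$ on the nodes put
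\[
h_k(z)=V_k(z)\big(r_k\,\cE_{k,z}(u)+r_k^{-1}\cD_{k,z}(u)\big)^{1/2},\qquad H_k(x)=\sum_{j\le k}h_j(z_j(x)).
\]

\begin{proposition}\label{grids}
For every $u$, $k$ and $z\in k\Z^2$ there is a connected set of nodes $G_{k,z}\subset B(z,8k)$ with the following properties.

(i) The oscillation of $u$ on $G_{k,z}$ is at most $h_k(z)$.

(ii) $G_{k,z}$ meets every connected set of nodes of diameter at least $k/4$ that meets $B(z,4k)$. It also meets $G_{k,z'}$ if $|z-z'|\le k$.

(iii) We have $|u(x)-u(y)|\le2H_k(x)$ if $y\in G_{k,z_k(x)}$, and also if $y$ lies in a black cluster of diameter at most $k$ that surrounds $x$.

Moreover, for $k\le n$ and $L\ge1$,
\begin{equation}\label{P}
\|\iota_nH_k\|_{L^2(B(0,L))}\le CZ_nL^{1/100}(k/n)^{1/5}E_n(u)^{1/2}.
\end{equation}
\end{proposition}

For the rest of this section we fix a realization and a regular subsequence. The letter $M$ denotes constants that do not depend on $n$.

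We note two consequences of Proposition \ref{grids}. By (iii) and \eqref{P}, a function $\iota_nu$ with bounded $E_n(u)$ is locally within $M(k/n)^{1/5}$, in $L^2$, of a function that is constant on boxes of side $k/n$. Therefore
\begin{equation}\label{compact}
\text{if $\|\iota_nv_n\|_{L^2}$ and $E_n(v_n)$ are bounded, then $\{\iota_nv_n\}$ is precompact in $L^2_{\rm loc}(\R^2)$.}
\end{equation}
Next let $u$ vanish outside $B(0,Ln)$, and take $\eps n/2<k\le\eps n$, where $\eps\le1$. Each $G_{k,z}$ is linked to the region where $u=0$ by a chain of at most $CL/\eps$ such sets, in which consecutive sets meet. A black cluster $K$ of diameter at least $\eps n$ meets one of these sets. Using also Theorem A(b) and \eqref{P}, we obtain
\begin{equation}\label{sup}
\max_K|u|+\|\iota_nu\|_{L^2}\le M(\eps,L)\,E_n(u)^{1/2}.
\end{equation}

For a circle-valued function $f$ on the white sites, let $d\arg f(y,y')$ be the principal argument of $f(y')/f(y)$. If $r_n\cE^*(f_n)$ is bounded, then the increments of $f_n$ along edges tend to zero uniformly. So for large $n$ the $1$-form $d\arg f_n$ has no circulation around triangles, and
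\begin{equation}\label{darg}
\|d\arg f_n\|^2=(1+o(1))\,\cE^*(f_n).
\end{equation}

\begin{lemma}\label{pairing}
Let $u_n\to u\in\mathfrak U$ and $f_n\to f\in\mathfrak T$ on the gaskets. Suppose that $r_n\cE(u_n)$ and $r_n\cE^*(f_n)$ are bounded, that $|f_n|=1$, and that $f_n=1$ outside $B(0,Ln)$. Then the limit \eqref{IGamma} exists, and $I(u_n,d\arg f_n)\to I_\Gamma(u,f)$.
\end{lemma}

\begin{proof}
By Proposition \ref{young}(i) there is $\eps>0$ such that $f_n$ oscillates by less than $1$ on each white path of diameter at most $\eps n$. Hence $\alpha_n=d\arg f_n$ is $\eps n$-exact.

Fix a small $s$ and a Riemann sum $\Sigma$ as in \eqref{IGamma}. For the loops of diameter at least $s$ that meet $B(0,L+1)$, cut the counterparts $\ell_n$ at the corresponding times. For large $n$ the resulting arcs $J_n$ have diameter at most $2sn$. The same is true of all other loops that meet the support of $\alpha_n$. We regard each of these as a single arc, on which $\alpha_n$ sums to zero by exactness. Then \eqref{Y1} gives
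\[
\Big|I(u_n,\alpha_n)-\sum_Ju_n(x_{J_n})\,\alpha_n(J_n)\Big|\le Ms^{1/4},
\]
with $M$ independent of $s$. By Theorem A(c) the finite sum tends to $\Sigma$. Thus every limit point of $I(u_n,\alpha_n)$ is within $Ms^{1/4}$ of every Riemann sum of mesh $s$. Both assertions follow.
\end{proof}

Together with Lemma \ref{resforms}(ii), this proves that \eqref{IGamma} exists for all $u\in\mathfrak U$ and $f\in\mathfrak T$.

\begin{lemma}\label{lower}
Let $v_n$ vanish outside $B(0,Ln)$, and let $E_n(v_n)$ be bounded. Then a subsequence converges on the gaskets to some $u\in\mathfrak F$ for which $\bar u$ exists. Along this subsequence $\iota_nv_n\to\bar u$ in $L^2(\R^2)$, and
\[
\cE_\Gamma(u)\le\liminf r_n\cE(v_n),\qquad \cD_\Gamma(u)\le\liminf r_n^{-1}\cD(v_n).
\]
\end{lemma}

\begin{proof}
By \eqref{compact}, \eqref{sup} and Lemma \ref{resforms}(i) we may assume that $v_n\to u$ on the gaskets, that the first inequality holds, and that $\iota_nv_n\to v$ in $L^2$ and almost everywhere.

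Given $f\in\mathfrak T$, take $f_n$ from Lemma \ref{resforms}(ii). By \eqref{stokes},
\[
|I(v_n,d\arg f_n)|=|\langle\nabla^\perp v_n,d\arg f_n\rangle|\le\big(r_n^{-1}\cD(v_n)\big)^{1/2}\big(r_n\|d\arg f_n\|^2\big)^{1/2}.
\]
Lemma \ref{pairing} and \eqref{darg} now give the second inequality.

It remains to identify $v$. Let $x$ lie on no loop, and let $K$ be the gasket that defines $u_s(x)$. For large $n$ the cluster $K_n$ surrounds $nx$ and has diameter at most $sn$. By Proposition \ref{grids}(iii),
\[
\big|v_n(nx)-\max_{K_n}v_n\big|\le2H_k(nx),\qquad sn\le k<2sn .
\]
Fatou's lemma and \eqref{P} give $\|v-u_s\|_{L^2}\le Ms^{1/5}$. Hence $\bar u$ exists and equals $v$.
\end{proof}

The next lemma shows that the circle-valued functions in \eqref{DGamma} detect all of the leakage energy.

\begin{lemma}\label{upper}
Let $u\in\mathfrak F$. Then $\bar u$ exists, and there are functions $v_n$ on the nodes such that
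\[
\iota_nv_n\to\bar u\ \text{ in }L^2(\R^2),\qquad r_n\cE(v_n)\to\cE_\Gamma(u),\qquad\limsup r_n^{-1}\cD(v_n)\le\cD_\Gamma(u).
\]
If $\cE_\Gamma(u)=0$, then the $v_n$ are flat.
\end{lemma}

\begin{proof}
Choose a white gasket whose outer loop $\ell^0$ surrounds a box containing a neighbourhood of the support of $u$. Let $U_n$ be the set of nodes inside $\ell^0_n$. Take $u_n$ from Lemma \ref{resforms}(ii), vanishing outside $U_n$.

Fix $\eps>0$. Call a black cluster in $U_n$ \emph{small} if its diameter is at most $\eps n$, and \emph{large} otherwise. Let $v_n^\eps$ minimize $\cD$ among the functions that vanish outside $U_n$, coincide with $u_n$ on the large clusters, and differ from $u_n$ by a constant on each small cluster. Then $\cE(v_n^\eps)=\cE(u_n)$. We claim that
\begin{equation}\label{claim}
\limsup_{n\to\infty}r_n^{-1}\cD(v^\eps_n)\le\cD_\Gamma(u).
\end{equation}
Granting this, put $v_n=v_n^{\eps_n}$ with $\eps_n\to0$ slowly. Then $v_n\to u$ on the gaskets, and Lemma \ref{lower}, applied to arbitrary subsequences, shows that $\bar u$ exists and that $\iota_nv_n\to\bar u$. So it suffices to prove \eqref{claim}. We pass to a subsequence that realizes the upper limit and assume that $\cD(v_n^\eps)>0$.

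\emph{Step 1. The optimal current.} Let $\alpha_n$ be the positive multiple of $\nabla^\perp v_n^\eps$ with $r_n\|\alpha_n\|^2=1$. It is supported inside $\ell_n^0$. By minimality and \eqref{stokes}, it has no circulation around white triangles, and $I(\mathbf 1_K,\alpha_n)=0$ for every small cluster $K$. By \eqref{circ} it is $\eps n$-exact. Moreover,
\begin{equation}\label{dual}
\big(r_n^{-1}\cD(v_n^\eps)\big)^{1/2}=\langle\nabla^\perp v_n^\eps,\alpha_n\rangle=I(u_n,\alpha_n).
\end{equation}
Along a further subsequence the large clusters are $K_n^1,\dots,K_n^m$, with $m$ fixed. The fluxes $\Phi_n^i=I(\mathbf 1_{K_n^i},\alpha_n)$ are bounded by \eqref{Y2}, so we may assume that $\Phi_n^i\to\Phi^i$.

\emph{Step 2. Making the fluxes rational.} Let $g_n^i$ minimize $\cD$ among the flat functions that equal $1$ on $K_n^i$ and vanish outside $U_n$. Put $\zeta_n^i=\nabla^\perp g_n^i/\cD(g_n^i)$. As in Step 1, $\zeta_n^i$ is $\eps n$-exact. For a black cluster $K\subset U_n$, the flux $I(\mathbf 1_K,\zeta_n^i)$ is $1$ if $K=K_n^i$ and $0$ otherwise. By \eqref{sup} we have $\cD(g_n^i)\ge r_n/M$, that is, $r_n\|\zeta_n^i\|^2\le M$. Then \eqref{Y2} gives $|I(u_n,\zeta_n^i)|\le M$.

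Given $\tau>0$, choose rational numbers $q^i$ with $|q^i-\Phi^i|<\tau$, and put
\[
\alpha_n'=\alpha_n+\sum_{i=1}^m(q^i-\Phi_n^i)\,\zeta_n^i .
\]
For large $n$, with $M$ independent of $\tau$,
\begin{equation}\label{close}
r_n^{1/2}\|\alpha_n'\|\le1+M\tau,\qquad|I(u_n,\alpha_n')-I(u_n,\alpha_n)|\le M\tau .
\end{equation}

\emph{Step 3. Passage to the limit.} By \eqref{stokes} and \eqref{circ}, every circulation of $\alpha_n'$ is an integer combination of the $q^i$. Let $p$ be $2\pi$ times their common denominator. Integrating $p\alpha_n'$ along white paths and taking the complex exponential, we obtain a circle-valued function $f_n$, equal to $1$ outside $\ell_n^0$, with
\[
\cE^*(f_n)\le p^2\|\alpha_n'\|^2 .
\]
Since $\|\alpha_n'\|\to0$, we have $d\arg f_n=p\alpha_n'$ for large $n$. By Lemma \ref{resforms}(i), a subsequence of $f_n$ converges on the gaskets to some $f\in\mathfrak T$ with $\cE_\Gamma^*(f)^{1/2}\le p(1+M\tau)$. By Lemma \ref{pairing} and \eqref{DGamma},
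\[
\lim I(u_n,\alpha_n')=p^{-1}I_\Gamma(u,f)\le(1+M\tau)\,\cD_\Gamma(u)^{1/2}.
\]
Combining this with \eqref{dual} and \eqref{close} and letting $\tau\to0$, we obtain \eqref{claim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mosco}]
Condition b) follows from Lemma \ref{upper}, the definition of $\cQ^\theta$ and a diagonal argument. For $\theta=0$ we use that the functions given by the lemma are flat.

To prove a), we may assume that $\iota_nv_n\to v$ weakly and that $\cQ_n(\iota_nv_n)$ converges to a finite limit $Q$. Since $\theta_n$ is bounded, so is $E_n(v_n)$. By \eqref{compact} the convergence is strong in $L^2_{\rm loc}$. We reduce the problem to functions of compact support.

Let $n/2<k\le n$, and let $L$ be a large integer. By Proposition \ref{grids}(iii) and \eqref{P},
\[
\sum_{z\in k\Z^2,\ |z|\le2Lk}\ \max_{G_{k,z}}|v_n|^2\le ML^{1/50},
\]
with $M$ independent of $L$. Hence there is an integer $i\in[L,2L]$ such that
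\[
|v_n|\le\tau_L:=(ML^{1/50-1})^{1/2}\quad\text{on}\quad G=\bigcup_{|z|=ik}G_{k,z}.
\]
Let $U$ be the set of nodes that can be reached from $B(0,Ln/4)$ without meeting $G$. By Proposition \ref{grids}(ii), $U\subset B(0,3Ln)$. Put
\[
w_n=\mathbf 1_U\,\mathrm{sgn}(v_n)\,(|v_n|-\tau_L)_+ .
\]
Every edge that leaves $U$ ends in $G$, so $|\nabla w_n|\le|\nabla v_n|$ on all edges. Lemma \ref{lower}, applied to $w_n$, gives $u^L\in\mathfrak F$ with
\[
\theta^{-1}\cE_\Gamma(u^L)+\cD_\Gamma(u^L)\le Q .
\]
If $\theta=0$, this holds because $r_n\cE(w_n)\le M\theta_n\to0$. Moreover, $|\overline{u^L}|\le|v|$ almost everywhere, and $|\overline{u^L}-v|\le\tau_L$ in $B(0,L/4)$. By dominated convergence $\overline{u^L}\to v$ in $L^2$ as $L\to\infty$. Hence $\cQ^\theta(v)\le Q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{welldef}]
The existence of \eqref{IGamma} and \eqref{ubar} has been shown. By Theorems \ref{mosco} and B, $\cQ^\theta$ is a closed quadratic form whose semigroup is a strong limit of sub-Markovian operators. Since $\cQ^\theta\le\cQ^0$, it remains to show that $\cQ^0$ is densely defined.

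Let $g$ be continuous with compact support, and choose $\ell^0$ and $U_n$ as in Lemma \ref{upper}. On each large black cluster in $U_n$ prescribe the constant $g(x/n)$, where $x$ is one of its sites. Let $v_n^\eps$ minimize $\cD$ among the flat functions that take these values and vanish outside $U_n$. As in Step 1 above, \eqref{dual} and \eqref{Y2} show that $r_n^{-1}\cD(v_n^\eps)$ is bounded. By Lemma \ref{lower}, a subsequence of $\iota_nv_n^\eps$ converges to a function $v^\eps$ in the domain of $\cQ^0$.

By the maximum principle $|v^\eps|\le\max|g|$, and $v^\eps$ vanishes outside $\ell^0$. The same principle shows that inside the outer loop of a large cluster, $v_n^\eps$ lies between the extreme values prescribed there. Almost every point is surrounded by arbitrarily small black gaskets, and each of them is large once $\eps$ is small. Hence $v^\eps\to g$ almost everywhere and in $L^2$ as $\eps\to0$.
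\end{proof}

\section{Scaling and low-lying spectrum of the limit operator}

Since $r_{[sn]}/r_n\to s^\beta$, the law of $\Gamma$ with its metrics is invariant under dilation by $s$ combined with multiplication of all resistances by $s^\beta$. It is also invariant under translations. Such a dilation multiplies $\cE_\Gamma$ by $s^{-\beta}$ and $\cD_\Gamma$ by $s^\beta$. Therefore, as random functionals of $v$,
\begin{equation}\label{scaling}
\cQ^\theta\big(v(\cdot/s)\big)\ \overset{\rm law}{=}\ s^\beta\,\cQ^{\theta s^{2\beta}}(v).
\end{equation}
Thus the limits with $\theta>0$ are rescalings of each other, and the termite limit $\theta=0$ is self-similar with time exponent $2-\beta$.

\begin{proposition}
For each $\theta\in[0,\infty)$ the semigroup $T^\theta$ is a.s.\ conservative.
\end{proposition}

\begin{proof}
Let $B=B(0,s)$ and $B_1=B(0,1)$. Since $\cQ^\theta\le\cQ^0$, we have
\[
|B|^{-1}\big(\mathbf 1_B,(1-A^\theta)^{-1}\mathbf 1_B\big)\ge|B|^{-1}\big(\mathbf 1_B,(1-A^0)^{-1}\mathbf 1_B\big).
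\]
By \eqref{scaling} the right-hand side has the law of $|B_1|^{-1}(\mathbf 1_{B_1},(1-s^{\beta-2}A^0)^{-1}\mathbf 1_{B_1})$. This tends to $1$ as $s\to\infty$, because $\beta<2$ and $A^0$ is densely defined. So the stationary function $(1-A^\theta)^{-1}1\le1$ has mean $1$, and hence equals $1$.
\end{proof}

\begin{corollary}
Under the assumption of Theorem \ref{main}, start the process \eqref{Xn} from the rescaled cell of a random point with a fixed probability density, independent of the environment. Then its finite-dimensional distributions, given the environment, converge weakly, in probability, to those of the Markov process with semigroup $T^\theta$ and the same initial density.
\end{corollary}

\begin{proof}
For a density in $L^2$ and continuous test functions with compact support, apply Theorem \ref{main} repeatedly. A general density is approximated in $L^1$. No mass is lost in the limit, since $T^\theta$ is conservative.
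\end{proof}

We now consider the bottom of the Dirichlet spectrum in a box,
\[
\lambda^\theta(s)=\inf\big\{\cQ^\theta(v):\ \|v\|_{L^2}=1,\ v=0\text{ outside }B(0,s)\big\}.
\]
By \eqref{scaling}, $\lambda^0(s)$ has the law of $s^{\beta-2}\lambda^0(1)$ for all $s$. The next statement shows that for $\theta>0$ the limit is neither the termite nor a Brownian motion.

\begin{proposition}
The families $\{s^{2-\beta}\lambda^1(s)\}_{s\le1}$ and $\{s^2\lambda^1(s)\}_{s\ge1}$ are tight in $(0,\infty)$.
\end{proposition}

\begin{proof}
Take $\theta_n=1$, $n/2<k\le n$ and $s\ge1$. For a function $u$ on the nodes, let $m_z$ be one of its values on $G_{k,z}$, where $z\in k\Z^2\cap B(0,3sn)$. For neighbouring points, $|m_z-m_{z'}|\le h_k(z)+h_k(z')$. The planar Sobolev inequality $\inf_a\|m-a\|_{\ell^2}\le C\|\nabla m\|_{\ell^1}$ and \eqref{P} give
\[
\inf_a\|\iota_nu-a\|_{L^2(B(0,2s))}\le Cs\,(W_n+Z_n)\,E_n(u)^{1/2},\qquad W_n^2=s^{-2}\sum_zV_k(z)^2 .
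\]
We pass to the limit by condition b), along a subsequence that realizes $\liminf(W_n+Z_n)$. This yields $s^2\lambda^1(s)\ge c\,(\liminf(W_n+Z_n))^{-2}$. By Fatou's lemma the expectation of this lower limit is bounded uniformly in $s$.

For the upper bound let $s\ge16$. Let $g$ equal $1$ on $B(0,sn/4)$, vanish outside $B(0,sn/2)$ and have Lipschitz constant $C/(sn)$. Form $\Pi g$ as in \eqref{Pi}, using the functions of Lemma \ref{cutoff}. Then $\Pi g=1$ on $B(0,sn/8)$, $\Pi g=0$ outside $B(0,3sn/4)$, and $\mathbb E\,E_n(\Pi g)\le C$. By Lemma \ref{lower},
\[
s^2\lambda^1(s)\le C\liminf\big(E_n(\Pi g)+Z_n\big),
\]
and the right-hand side has bounded expectation.

The density argument of Section 4, applied with a loop $\ell^0\subset B(0,1)$, shows that $\lambda^0(1)<\infty$. For $1\le s\le16$ we have $\lambda^1(s)\le\lambda^0(1)$. For $s\le1$, by \eqref{scaling}, $s^{2-\beta}\lambda^1(s)$ has the law of $\lambda^{s^{2\beta}}(1)$, which lies between $\lambda^1(1)>0$ and $\lambda^0(1)$.
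\end{proof}

\section{Appendix 1. Estimates for one phase}

For nonnegative random variables we write $\xi_k(z)=O(w_k)$ if $\xi_k(z)/w_k$ is bounded in every $L^q(\mathbb P)$, $q<\infty$, uniformly in $k$ and $z$. Such bounds can be multiplied. The maximum of $C(k/j)^2$ variables that are $O(w_j)$ is $O((k/j)^\eta w_j)$ for every $\eta>0$.

For $z\in\Z^2$ we introduce three quantities.
\begin{itemize}
\item $\rho_k(z)$ is the largest value of $R_{B(z,8k)}(a,b)$ over sites $a,b$ joined by a monochromatic path in $B(z,4k)$.
\item $\kappa_k(z)$ is the least value of $\cE(w)$ over functions $w$ on the black sites with $w=1$ in $B(z,k)$ and $w=0$ outside $B(z,2k)$.
\item $N_k(z)$ is the largest size of a family, contained in $B(z,4k)$, of disjoint monochromatic paths or of disjoint arcs, each of diameter at least $k/4$.
\end{itemize}

We shall use the following interpolation. Let $0\le\phi_z\le1$, $z\in k\Z^2$, equal $1$ in $B(z,k)$ and vanish outside $B(z,2k)$. For a Lipschitz function $g$ put
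\begin{equation}\label{Pi}
\Pi g=\frac{\sum_zg(z)\phi_z}{\sum_z\phi_z};\qquad\text{then}\quad|\nabla\Pi g|^2\le Ck^2\,\mathrm{Lip}(g)^2\sum_z|\nabla\phi_z|^2\quad\text{on each edge.}
\end{equation}
To see this, subtract from $g$ its value near the edge and note that the denominator is at least $1$.

Strong tail bounds for resistances are also proved in \cite{DMMY}. We derive the version we need directly from the convergence theorem.

\begin{lemma}\label{moments}
We have $N_k=O(1)$, $\rho_k=O(r_k)$ and $\kappa_k=O(1/r_k)$.
\end{lemma}

\begin{proof}
We may take $z=0$ and $k$ large. Each path or arc counted by $N_k$ crosses one of a bounded number of annuli of fixed ratio. If $m$ disjoint arcs cross an annulus, the sectors between them contain at least $m/2$ disjoint monochromatic crossings. By the RSW and BK inequalities, $N_k$ has exponential tails, uniformly in $k$; see \cite{AB,Gr}.

By symmetry it suffices to consider black paths in the definition of $\rho_k$. Let $Y_k(z)$ be the maximum of $\sum_iR_{B(z,8k)}(a_i,b_i)$ over families of disjoint self-avoiding black paths in $B(z,4k)$, with ends $a_i,b_i$ and diameters at least $k$.

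\emph{Step 1. The variables $Y_k/r_k$ and $r_k\kappa_k$ are tight.} Consider the event that a single path as above has $R_{B(0,8k)}(a,b)>\Lambda r_k$. Given the colours in $B(0,4k)$, this event is preserved when other sites are made white. By the Harris and RSW inequalities, conditionally on it there is, with probability at least $c$, a white circuit around $B(0,4k)$ inside $B(0,8k)$. In that case a whole cluster in $B(0,8k)$, of diameter at least $k$, has resistance diameter larger than $\Lambda r_k$. By Theorem A the probability of this is small for large $\Lambda$, uniformly in $k$. Since there are at most $N_k$ paths, $Y_k/r_k$ is tight.

By Menger's theorem, the black crossings of $\{k\le|x|\le5k/4\}$ can be blocked by a set $S$ of at most $N_k$ black sites of this annulus. Let $S'$ be such a set for $\{7k/4\le|x|\le2k\}$. For $a\in S$, $b\in S'$ let $u_{ab}$ be the function of least energy with $u_{ab}(a)=1$ and $u_{ab}(b)=0$. Give each black edge the length $\max_{a,b}|\nabla u_{ab}|$. Every black path from $B(0,k)$ to the outside of $B(0,2k)$ then has length at least $1$. Testing with $(1-\mathrm{dist}(\cdot,B(0,k)))_+$ in this metric, we get
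\[
\kappa_k\le\sum_{a\in S,\,b\in S'}R(a,b)^{-1}.
\]
Here $|a-b|\ge k/2$. Since $\pi$ is uniformly continuous on each gasket, Theorem A shows that $r_k\kappa_k$ is tight.

\emph{Step 2. Subadditivity.} Let $\xi_k$ stand for $Y_k$ or for $k^2\kappa_k$. We claim that for $j\le k/16$
\begin{equation}\label{subadd}
\xi_k(0)\le C\sum_{z\in j\Z^2\cap B(0,4k)}\xi_j(z).
\end{equation}
For $\kappa_k$ this follows from \eqref{Pi} at scale $j$. For $Y_k$, cut each path into disjoint pieces with diameters in $[j,2j]$ and use the triangle inequality for resistances. Each piece lies in some $B(z,4j)$ with $B(z,8j)\subset B(0,8k)$. The edges between consecutive pieces cost only a constant factor, because the resistance between distinct sites is at least $1/6$.

\emph{Step 3. Moments.} Put $w_k=r_k$ or $w_k=k^2/r_k$, respectively. By \eqref{potter}, $w_k/w_j\ge c(k/j)^{1/2}$. Fix $q\ge8$, and let $\mu_k=\|\xi_k\|_q/w_k$, which is finite. The sum in \eqref{subadd} splits into a bounded number of sums of independent variables. With $m=k/j$, Rosenthal's inequality gives
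\[
\mu_k\le C_q\,m^{-1/2}\big(m^2\,\mathbb E\xi_j/w_j+m^{2/q}\mu_j\big).
\]
For any $\Lambda$ we also have $\mathbb E\xi_j/w_j\le\Lambda+\mathbb P(\xi_j>\Lambda w_j)^{1/2}\mu_j$. Choose $m$ so that $C_qm^{-1/4}\le1/4$. Then choose $\Lambda$, by Step 1, so that $C_qm^{3/2}\,\mathbb P(\xi_j>\Lambda w_j)^{1/2}\le1/4$ for all $j$. We get $\mu_{mj}\le C+\mu_j/2$, so $\mu_k$ is bounded. Thus $Y_k=O(r_k)$ and $\kappa_k=O(1/r_k)$.

Finally, sorting the paths by their diameter, we bound the black part of $\rho_k(0)$ by
\[
\sum_{j\le k}\ \max_{z\in j\Z^2\cap B(0,4k)}Y_j(z).
\]
This is $O(r_k)$ by \eqref{potter}.
\end{proof}

\section{Appendix 2. Proofs of Propositions \ref{young} and \ref{grids}}

We start with a deterministic inequality. Let $o_{j,z}(g)$ be the largest oscillation of $g$ on a black path in $B(z,8j)$. By the definition of effective resistance,
\begin{equation}\label{osc}
o_{j,z}(g)^2\le\rho_{2j}(z)\,\cE_{j,z}(g).
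\end{equation}
Similarly, suppose that $\alpha$ has no circulation along white circuits in $B(z,8j)$. Then it is a gradient on the white subgraph of this box, and every arc $J\subset B(z,4j)$ satisfies
\begin{equation}\label{arc}
|\alpha(J)|\le\rho_j(z)^{1/2}\,\|\alpha\mathbf 1_{B(z,8j)}\| .
\end{equation}

\begin{lemma}\label{sewing}
Consider a family of disjoint arcs of diameter at most $m$. Suppose that $\alpha$ has no circulation along white circuits in $B(x,9m)$, for each site $x$ of these arcs. Then
\[
\sum_J\Big|\int_Jg\alpha-g(x_J)\alpha(J)\Big|\le C\|\alpha\|\sum_{j\le m}\ \max_z\big(N_j(z)\rho_j(z)^{1/2}\big)\Big(\sum_zo_{j,z}(g)^2\Big)^{1/2},
\]
where $z$ runs over the points of $j\Z^2$ within distance $j$ of the arcs.
\end{lemma}

\begin{proof}
An arc of diameter at least $j$ can be cut into arcs with diameters in $[j,2j)$. To do so, repeatedly remove the shortest initial piece of diameter $j$, and attach the remainder to the last piece. For $j=1$ the pieces are single steps.

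Cut each $J$ in this way, with the largest $j$ not exceeding its diameter. Cut the pieces with $j/2$, and continue down to single steps. Let $\hat P$ denote the arc from which a piece $P$ was cut. For a single step, $\int_Pg\alpha=g(x_P)\alpha(P)$. So, by telescoping,
\[
\int_Jg\alpha-g(x_J)\alpha(J)=\sum_j\ \sum_{P\subset J\text{ of level }j}\big(g(x_P)-g(x_{\hat P})\big)\,\alpha(P).
\]
Let $P$ have level $j$, and let $z=z_j(x_P)$. Then $P\subset B(z,4j)$ and $\hat P\subset B(z,8j)$. The first factor is therefore at most $o_{j,z}(g)$ in absolute value, and the second satisfies \eqref{arc}. The pieces of level $j$ of all the arcs are disjoint, so at most $N_j(z)$ of them correspond to a given $z$. The Cauchy--Schwarz inequality in $z$ completes the proof.
\end{proof}

The next lemma gives cut-off functions whose energies have the right order in both phases at once.

\begin{lemma}\label{cutoff}
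For all $k$ and $z$ there is a function $0\le\phi\le1$ on the nodes, equal to $1$ in $B(z,k)$ and to $0$ outside $B(z,2k)$, such that
\[
\cE(\phi)=O(1/r_k),\qquad\cD(\phi)=O(r_k).
\]
\end{lemma}

\begin{proof}
Let $z=0$. For $k<256$ take an indicator function. Otherwise let $w$ be the maximum of $[0,1]$-valued minimizers for $\kappa_{k/8}(z')$ over $z'\in(k/8)\Z^2\cap B(0,5k/4)$. Then $w=1$ in $B(0,5k/4)$, $w=0$ outside $B(0,3k/2)$, and $\cE(w)=O(1/r_k)$. Let $w_0:\R^2\to[0,1]$ take the same values on these two sets and have Lipschitz constant $C/k$. Put $g=w-w_0$ at black sites and $g=0$ at white triangles.

Starting from $w_0+g$, minimize $\cD$ over the values at the white triangles, and over additive constants on the black clusters, that are contained in the ring $\{9k/8\le|x|\le13k/8\}$. The minimizer $\phi$ has the required boundary values, and $\cE(\phi)=\cE(w)$. Let $\alpha=\nabla^\perp\phi$. By minimality and \eqref{circ}, $\alpha$ has no circulation along white circuits in any box contained in the ring. By minimality and \eqref{stokes},
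\[
\|\alpha\|^2=\langle\nabla^\perp w_0,\alpha\rangle+I(g,\alpha)\le C\|\alpha\|+|I(g,\alpha)| .
\]

Let $j_0=k/256$. Cut the loops of diameter at least $j_0$ into arcs with diameters in $[j_0,2j_0)$, and regard each smaller loop as one arc. Keep only the arcs that meet the support of $g$. Lemma \ref{sewing} applies to this family with $m=2j_0$.

For the small loops $\alpha(J)=0$. The number of the other arcs is $O(1)$, and $|g|\le1$. So \eqref{arc} gives $\sum_J|g(x_J)\alpha(J)|\le O(r_k^{1/2})\|\alpha\|$. Next, $o_{j,z}(g)\le o_{j,z}(w)+Cj/k$, and there are at most $C(k/j)^2$ relevant points $z$. By \eqref{osc}, the error in Lemma \ref{sewing} is at most $\|\alpha\|$ times
\[
C\sum_{j\le k}\max_z\big(N_j\rho_j^{1/2}\big)\Big(\max_z\rho_{2j}^{1/2}\,\cE(w)^{1/2}+1\Big)=\sum_{j\le k}O\big((k/j)^{1/8}r_j^{1/2}\big)=O(r_k^{1/2}).
\]
Here we used Lemma \ref{moments} and \eqref{potter}. Hence $\cD(\phi)=\|\alpha\|^2=O(r_k)$. Truncating $\phi$ to $[0,1]$ does not increase either energy.
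\end{proof}

\begin{proof}[Proof of Proposition \ref{grids}]
If $k<256$, let $G_{k,z}$ consist of the nodes of all faces of $\cN$ that meet $B(z,4k)$. The oscillation of $u$ on this set is at most $C(\cE_{k,z}(u)+\cD_{k,z}(u))^{1/2}$.

Now let $k\ge256$, $j=k/32$ and $z'\in j\Z^2\cap B(z,4k)$. Apply Lemma \ref{cutoff} at $(j,z')$ to the reversed colouring. This gives a function $\phi$ on the faces of $\cN$. The squares of its jumps sum to $O(r_j)$ over the strong edges of $\cN$, and to $O(1/r_j)$ over the weak edges. For $0<t<1$, the boundary of $\{\phi>t\}$ contains a simple circuit of $\cN$ that surrounds $B(z',j/2)$ and lies in $B(z',3j)$. By the coarea formula and the Cauchy--Schwarz inequality,
\[
\int_0^1\sum_{e\in\partial\{\phi>t\}}|\nabla u(e)|\,dt\le O(r_j^{1/2})\,\cE_{k,z}(u)^{1/2}+O(r_j^{-1/2})\,\cD_{k,z}(u)^{1/2},
\]
where the $O$-terms do not depend on $u$. Hence there is such a circuit on which the oscillation of $u$ is at most the right-hand side.

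The closed Jordan domains of these circuits cover $B(z,4k)$, and each has diameter less than $k/4$. Keep the domains that are maximal under inclusion, and let $G_{k,z}$ be the set of nodes on their boundaries. If two maximal domains intersect, then so do their boundaries, and by planarity they share a node. So $G_{k,z}$ is connected. A connected set of diameter at least $k/4$ that meets $B(z,4k)$ must leave one of the domains, and therefore meets $G_{k,z}$.

The number of circuits is bounded. Thus for all $k$, assertion (i) holds with some variable $W_k(z)=O(1)$, independent of $u$, in place of $V_k(z)$. We now define
\[
V_k(z)=1+W_k(z)+N_k(z)+r_k^{-1}\big(\rho_k(z)+\rho_{2k}(z)\big).
\]
It is $O(1)$ by Lemma \ref{moments}.

The set $G_{k,z}$ has diameter at least $k$ and meets $B(z,k)$. This gives the second part of (ii). It also shows that $G_{j,z_j(x)}$ meets $G_{2j,z_{2j}(x)}$. The node whose cell contains $x$ lies in $G_{1,z_1(x)}$. Adding the oscillations, we get $|u(x)-u(y)|\le H_k(x)$ for $y\in G_{k,z_k(x)}$.

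Let $K$ be a black cluster of diameter at most $k$ that surrounds $x$, and let $j$ be the least power of two with $j\ge\mathrm{diam}\,K$. Then $K$ lies in $B(z_j(x),4j)$ and meets $G_{j,z_j(x)}$. By the definition of $\rho_j$, the oscillation of $u$ on $K$ is at most $h_j(z_j(x))$. This proves (iii).

Finally, for $j\le n$ we have $r_j\cE+r_j^{-1}\cD\le C(n/j)^{3/2}E_n$ by \eqref{potter}. The boxes $B(z,16j)$ have bounded overlap, so \eqref{Zn} gives
\[
\|\iota_nH_k\|_{L^2(B(0,L))}\le C\sum_{j\le k}\frac jn\,Z_n\Big(\frac{Ln}j\Big)^{1/100}\Big(\frac nj\Big)^{3/4}E_n(u)^{1/2}.
\]
This implies \eqref{P}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{young}]
For $j\le n$ and $z\in j\Z^2\cap B(0,2Ln)$ we have
\[
V_j(z)\le CZ_n(Ln/j)^{1/100},\qquad r_j\le C(j/n)^{1/2}r_n .
\]
Assertion (i) follows from $\rho_j\le V_jr_j$, with $sn\le j<2sn$.

In (ii) we discard the arcs that do not meet the support of $\alpha$. By Lemma \ref{sewing} and \eqref{osc}, the left-hand side of \eqref{Y1} is at most
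\[
C\|\alpha\|\,\cE(g)^{1/2}\sum_{j\le sn}r_j\max_zV_j(z)^2\le CZ_n^2L\,s^{1/4}r_n\,\cE(g)^{1/2}\|\alpha\| .
\]
To prove \eqref{Y2}, take $\eps n/160<k\le\eps n/80$. Cut the loops of diameter at least $k$ into arcs with diameters in $[k,2k)$, and regard each smaller loop as one arc. For the smaller loops $\alpha(J)=0$. At most $C(\eps,L)Z_n$ of the other arcs meet the support of $\alpha$. By \eqref{arc}, each of them satisfies $|g(x_J)\alpha(J)|\le C(\eps,L)Z_n\,b\,r_n^{1/2}\|\alpha\|$. It remains to apply \eqref{Y1} with $s=\eps/40$.
\end{proof}

\end{document}
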